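\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Roman{ass}}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Exp}{Exp}
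\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stein's method for asymptotic equivalence]{Stein's method for asymptotic equivalence of density estimation and white noise in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1996, Nussbaum proved that a sample from a density on the unit interval is asymptotically as informative as a signal in Gaussian white noise, provided that the smoothness exceeds $1/2$. The known proofs rely on binomial splitting, which does not reach the natural threshold $d/2$ in general dimension. We replace it by an exchangeable pair argument, which has a parallel in the work of Dey and Terlov on conditional central limit theorems. For H\"older, Sobolev and Besov balls of smoothness $s$ on $[0,1]^d$, with densities bounded away from zero, we show that the Le Cam distance between the two experiments has exact order $n^{-(2s-d)/(4s+2d)}$ if $s>d/2$, and stays bounded away from zero if $s\le d/2$. The upper bound holds on an arbitrary sample space, under a condition on approximation in mean square. We apply it to densities on manifolds and to classes of mixed smoothness.
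\end{abstract}

\keywords{Stein's method, exchangeable pairs, Le Cam distance, asymptotic equivalence, density estimation, rate of convergence}
\subjclass[2020]{Primary 62B15, 60F05; Secondary 62G07, 62E17}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic principle of asymptotic statistics is that regular models with many observations look Gaussian. Le Cam's theory~\cite{LeCam} gives it a very strong form. Two sequences of experiments are asymptotically equivalent if the data of each can be turned into the data of the other, by a randomization that does not know the parameter, with vanishing error in total variation. Every risk bound for a bounded loss then passes from one model to the other. The first such theorems for nonparametric models were proved by Brown and Low~\cite{BL} for regression and by Nussbaum~\cite{Nu} for density estimation, both on an interval. Rei\ss~\cite{Re} extended the result for Gaussian regression to dimension $d$ and smoothness $s>d/2$. To our knowledge, the corresponding statement for density estimation has remained open.

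In this article we prove that statement in every dimension, and we find the exact order of the Le Cam distance for every $s>d/2$. The precise result is Theorem~\ref{th:cube}. The rest of this section reviews the literature, explains the method and lists our assumptions.

\subsection{Asymptotic equivalence}\label{ssec:ae}
Let $(\mathcal X,\mu)$ be a standard Borel probability space and $\Theta$ a set of probability densities with respect to $\mu$. In the \emph{density experiment} $\cD_n$ one observes $n$ independent points with density $f\in\Theta$. In the \emph{white noise experiment} $\cG_n$ one observes
\begin{equation}\label{eq:wn}
Y(h)=2\sqrt n\int h\sqrt f\,d\mu+\xi(h),\qquad h\in L^2(\mu),
\end{equation}
where $\xi$ is an isonormal Gaussian process. We identify $Y$ with its coordinates in an orthonormal basis. For experiments $\mathcal P=(P_f)$ and $\mathcal Q=(Q_f)$, the deficiency and the Le Cam distance are
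\[
\delta(\mathcal P,\mathcal Q)=\inf_{\mathsf K}\sup_{f}\tv(\mathsf KP_f,Q_f),\qquad
\Delta(\mathcal P,\mathcal Q)=\max\{\delta(\mathcal P,\mathcal Q),\delta(\mathcal Q,\mathcal P)\},
\]
where $\mathsf K$ runs over Markov kernels.

\begin{thm}[Nussbaum~\cite{Nu}]
Let $\Theta$ be the set of densities on $[0,1]$ that lie in a fixed H\"older ball of smoothness $s>1/2$ and are bounded below by a fixed $\eps>0$. Then $\Delta(\cD_n,\cG_n)\to0$.
\end{thm}

Brown and Zhang~\cite{BZ} showed that the conclusion fails at $s=1/2$. Carter~\cite{Ca} gave an approach through multinomial experiments, and Brown, Carter, Low and Zhang~\cite{BCLZ} built explicit kernels from the Haar system. The sharpest quantitative results we know are due to Ray and Schmidt-Hieber~\cite{RS}. For $d=1$ and $1/2<s\le1$ they prove matching bounds of order $n^{-(2s-1)/(4s+2)}$, and they also track the effect of small densities. In finite dimensional exponential families the distance is $O(n^{-1/2})$ by a result of Mammen~\cite{Ma}.

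The nonparametric results above rest on the fact behind the construction of Koml\'os, Major and Tusn\'ady~\cite{KMT}. Given the number of points in a cell, the number in one half of it is binomial. This ties the proofs to piecewise constant approximation, which cannot exploit more than one derivative. A heuristic count shows the cost. With at most $n$ cells, and with an optimal preliminary estimator subtracted first, the binning error is negligible only if $s>d^2/4$. This exceeds $d/2$ when $d\ge3$. Piecewise polynomials would remove the problem, but the conditional law of fine moments given coarse moments is not explicit. Cattaneo and Yu~\cite{CY} point out the same obstacle in strong approximation.

\subsection{Stein's method}
An exchangeable pair $(W,W')$ satisfies $\E(F(W')-F(W))=0$ for all $F$. Stein~\cite{St} expanded this identity in $\Delta W=W'-W$ and obtained normal approximation from the first two conditional moments of $\Delta W$.

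Dey and Terlov~\cite{DT} extended the method to the law of $W$ given $Y=k$. Their key idea is to use an exchangeable pair of the \emph{unconditioned} model, in which $Y$ is allowed to move. They expand in $\Delta W$ only. The move of $Y$ is treated exactly, by comparing the neighbouring slices $\{Y=k\}$ and $\{Y=k-1\}$. The interaction between the two moves is absorbed by a change of the variable $W$, and $Y$ is left alone. No formula for the conditional law is needed.

We use an interpolation from the theory of Wasserstein bounds. Bonis~\cite{Bo} and Fang and Koike~\cite{FK23} run the Ornstein--Uhlenbeck semigroup and express its velocity through an exchangeable pair and Hermite polynomials. For the cancellation of third order terms by exchangeability see~\cite{FK22}, and for recent sharp Euclidean bounds see~\cite{FSWW}. A velocity field gives a coupling by the following superposition principle.

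\begin{thm}[{\cite[Theorem 8.2.1]{AGS}}]\label{th:ags}
Let $(\nu_r)_{r\in[0,1]}$ be a weakly continuous family of probability measures on $\R^N$. Suppose that $\partial_r\nu_r+\operatorname{div}(v_r\nu_r)=0$ in the sense of distributions, for a Borel field $v$ with $\int_0^1\!\int|v_r|^2d\nu_r\,dr<\infty$. Then there is a random absolutely continuous path $\omega$ such that $\omega_r$ has law $\nu_r$ for all $r$, and almost surely $\dot\omega_r=v_r(\omega_r)$ for almost every $r$.
\end{thm}

\subsection{Strategy}
Near a fixed density $f_0$, the sample is close to an exponential family with a sufficient statistic $S$ whose dimension may be of order $n$. We split $S$ into blocks $S_1,S_2,\dots$, from coarse to fine. Each block in turn plays the role of $W$ in~\cite{DT}, and the coarser blocks play the role of $Y$.

Resampling one observation moves all blocks at once. We carry out this move one block at a time, starting with the coarsest, so that $Y$ has already moved when we expand in $W$. After adding a little Gaussian noise, the slices at $Y$ and at $Y+\Delta Y$ can be compared by an explicit likelihood ratio. The result is a flow that carries $S$ to a Gaussian vector, and that charges each interaction between two blocks to the finer one.

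The flow depends only on $f_0$, so it defines Markov kernels. Their error at the parameter $\theta$ is controlled by the variance of a single number, the component of the velocity in the direction $\theta$. This variance must be computed under the law tilted by $\theta$, which is in general nearly singular to the untilted one. The computation is possible because the tilt preserves independence. Finally, as in~\cite{Nu}, we estimate $f_0$ from half of the data.

\subsection{Toy example}
Take $n$ uniform points in $[0,1]$ and an interval $I$. Let $Y$ count the points in $I$, and let $W$ be the count in the left half of $I$ minus the count in the right half. If we resample a randomly chosen point, then, conditionally on the sample,
\[
n\,\E\,\Delta W=-W,\qquad n\,\E(\Delta W)^2=n|I|+Y,\qquad n\,\E\,\Delta W\Delta Y=(1-|I|)W.
\]
The last term is the interaction between the two moves. It reflects the fact that $W/\sqrt Y$, and not $W$, should be matched with a normal variable. If $W$ and $Y$ are replaced by polynomial moments over $I$ and its halves, the binomial conditional law is lost. The three conditional moments are still sums of independent terms, and this is the structure we use.

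\subsection{Assumptions}
The first assumption describes a scale of approximation spaces.

\begin{ass}\label{ass:V}
There are finite dimensional spaces $\cV_0\subseteq\cV_1\subseteq\cdots$ of bounded measurable functions, with $\cV_0$ the constants, and there is a constant $K$ such that
\[
\sup_x|v(x)|^2\le K2^j\|v\|_2^2\qquad\text{for all }v\in\cV_j,\ j\ge0.
\]
\end{ass}

Let $H_j=\cV_j\ominus\cV_{j-1}$ for $j\ge1$, and let $\psi_j$ be a vector of functions that form an orthonormal basis of $H_j$. Applying the assumption to $v=\la\psi_j(x),\psi_j(\cdot)\ra$ gives
\begin{equation}\label{eq:ker}
|\psi_j(x)|^2\le K2^j\qquad\text{for all }x.
\end{equation}
The same argument for $\cV_j$, followed by integration in $x$, gives $\dim\cV_j\le K2^j$.

\begin{ass}\label{ass:f}
There is $\eps\in(0,1)$ such that $\eps\le f\le1/\eps$ for all $f\in\Theta$.
\end{ass}

\begin{ass}\label{ass:s}
There are $\gamma>1/2$ and $R>0$ such that $\dist_{L^2}(f,\cV_j)\le R2^{-\gamma j}$ for all $f\in\Theta$ and $j\ge0$.
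\end{ass}

On the cube, smoothness $s$ corresponds to $\gamma=s/d$.

\subsection{Notations}\label{ssec:not}
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\mu)$, $\|\cdot\|_{L^q(\pr)}$ is a moment norm, and $|\cdot|$ is the Euclidean norm, also for tensors. We write $\sd$ for standard deviation.
\item $\lesssim$ and $O(\cdot)$ hide constants that depend only on the fixed parameters of the statement at hand. They never depend on $n$, $f$ or $f_0$.
\item $u_j$ is the orthogonal projection of $u$ on $H_j$ for $j\ge1$, and
\[
A(u):=\sum_{j\ge1}\|u_j\|_4,\qquad B(u):=\sum_{j\ge1}2^{j/2}\|u_j\|_2 .
\]
\item $\rho_n:=n^{-(2\gamma-1)/(4\gamma+2)}$.
\item For a random vector $U$, $\Exp(U)$ is the family of laws with densities proportional to $e^{\la\theta,\cdot\ra}$ with respect to the law of $U$.
\item Experiments $(P_f)$ and $(Q_f)$ are \emph{close with error $e(f)$} if there are kernels $\mathsf K,\mathsf K'$, not depending on $f$, with $\tv(\mathsf KP_f,Q_f)\le e(f)$ and $\tv(\mathsf K'Q_f,P_f)\le e(f)$ for every $f$. Errors add under composition.
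\end{itemize}
We use three standard facts. If $dP_f=L_f(T)\,dP$ for a statistic $T$, then observing $T$ alone is close to $(P_f)$ with error zero; the reverse kernel is the conditional law of $P$ given $T$. Samples of size $n$ from $f$ and $f'$ are within $\sqrt n\|\sqrt f-\sqrt{f'}\|_2$ in total variation. Two shifts of a standard Gaussian are within the norm of the difference of their means.

\subsection{Road map}
Section~\ref{sec:local} contains the local result and Section~\ref{sec:global} the global ones. Section~\ref{sec:appl} treats the cube, including the lower bound, and further examples. The exchangeable pair argument is in Section~\ref{sec:proofs}, and the preliminary estimators are built in Section~\ref{sec:est}. We close with open questions in Section~\ref{sec:closing}. One expansion needed for the lower bound is left to the appendix.

\section{Main results: Local case}\label{sec:local}

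\begin{thm}[Local equivalence]\label{th:local}
Suppose that Assumptions~\ref{ass:V} and~\ref{ass:f} hold, and that $\Theta$ lies in the $L^2$ closure of $\bigcup_j\cV_j$. Fix $f_0\in\Theta$ and $n\ge2$. Then $\cD_n$ and $\cG_n$ are close with error
\[
C\left(B(f-f_0)+\sqrt n\,A(f-f_0)^2\right),
\]
where $C$ depends only on $K$ and $\eps$.
\end{thm}

No smoothness of $f_0$ enters the constant, and $\sqrt n\|f-f_0\|_2$ may be large. The theorem follows from a comparison of two exponential families. Let $J=\lfloor\log_2n\rfloor$ and $\psi=(\psi_1,\dots,\psi_J)$, a function with values in some $\R^N$. For independent $X_1,\dots,X_n$ with density $f_0$ put
\begin{equation}\label{eq:S}
\varphi=\frac{\psi}{f_0},\qquad S=\frac1{\sqrt n}\sum_{i=1}^n\varphi(X_i),\qquad \Sigma=\int\frac{\psi\psi^T}{f_0}\,d\mu .
\end{equation}
Since $\int\psi\,d\mu=0$, the vector $S$ is centered with covariance $\Sigma$. Moreover $\eps I\preceq\Sigma\preceq\eps^{-1}I$. Let $Z\sim N(0,\Sigma)$. To $u=f-f_0$ we attach
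\begin{equation}\label{eq:theta}
\theta=\sqrt n\int u\psi\,d\mu,\qquad v=\sum_{j\le J}u_j,\qquad g=\frac v{f_0},\qquad g_j=\frac{u_j}{f_0},
\end{equation}
so that $\la\theta,S\ra=\sum_ig(X_i)$. By Assumption~\ref{ass:V}, $\sum_j\|g_j\|_\infty\lesssim B(u)$.

\begin{prop}\label{prop:exp}
The experiments $\Exp(S)$ and $\Exp(Z)$, indexed by $f$ through~\eqref{eq:theta}, are close with error $O(B(u)+\sqrt nA(u)^2)$.
\end{prop}

We prove the proposition in Section~\ref{sec:proofs} and deduce the theorem here.

\begin{proof}[Proof of Theorem~\ref{th:local}]
Total variation is at most one, so only parameters with $B(u)\le1$ need attention. For these, $g$ and $v$ are $O(1)$. Also $u=\sum_{j\ge1}u_j$, because $\int u\,d\mu=0$. Hence
\begin{equation}\label{eq:tail}
\sqrt n\|u-v\|_2\le B(u),\qquad\|v\|_4\le A(u).
\end{equation}

Let $f_g=f_0e^g/\int f_0e^g\,d\mu$. Since $\int f_0g\,d\mu=0$, we have $|f_g-f_0-v|\lesssim g^2+\|g\|_2^2$. Therefore
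\[
\|\sqrt f-\sqrt{f_g}\|_2\lesssim\|f-f_g\|_2\lesssim\|u-v\|_2+\|v\|_4^2 .
\]
By~\eqref{eq:tail}, we may replace $f$ by $f_g$ in $\cD_n$ within the stated error. For a sample from $f_g$ the statistic $S$ is sufficient, and its laws form $\Exp(S)$.

For the white noise, $\sqrt f-\sqrt{f_0}=u/(\sqrt f+\sqrt{f_0})$ gives
\[
\Bigl|2\sqrt f-2\sqrt{f_0}-\frac v{\sqrt{f_0}}\Bigr|\lesssim|u-v|+|u||v|\lesssim|u-v|+v^2 .
\]
So, within the stated error, we may replace $2\sqrt f$ in~\eqref{eq:wn} by $2\sqrt{f_0}+v/\sqrt{f_0}$. In this model $Y(\psi/\sqrt{f_0})$ is sufficient and has law $N(\Sigma\theta,\Sigma)$. These laws form $\Exp(Z)$, and Proposition~\ref{prop:exp} finishes the proof.
\end{proof}

\section{Main results: Global case}\label{sec:global}

\begin{thm}[General sample space]\label{th:global}
Under Assumptions~\ref{ass:V}, \ref{ass:f} and~\ref{ass:s},
\[
\Delta(\cD_n,\cG_n)\le Cn^{-\frac{2\gamma-1}{4\gamma+2}}\qquad\text{for all }n\ge1,
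\]
where $C$ depends only on $K,\eps,\gamma$ and $R$.
\end{thm}

The center $f_0$ is supplied by the next lemma, which is proved in Section~\ref{sec:est}. Fix a countable set $\Theta_0\subseteq\Theta$ that is dense in $\Theta$ for the $L^2$ norm.

\begin{lem}\label{lem:est}
Under the same assumptions, each of $\cD_n$ and $\cG_n$ has an estimator $\hat f$ with values in $\Theta_0$ such that
\[
\sup_{f\in\Theta}\E_f\bigl(B(f-\hat f)+\sqrt nA(f-\hat f)^2\bigr)\lesssim\rho_n .
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th:global}]
We may take $n\ge4$. Write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$, so that $\cD_n=\cD_{n_1}\otimes\cD_{n_2}$. Compute $\hat f$ from the first factor and keep that factor unchanged. To the second factor apply the kernels of Theorem~\ref{th:local} with $f_0=\hat f$. Since $\Theta_0$ is countable, this defines Markov kernels in both directions. Their error is at most the expectation of the local error, so
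\[
\Delta(\cD_{n_1}\otimes\cD_{n_2},\ \cD_{n_1}\otimes\cG_{n_2})\lesssim\rho_n .
\]
Now compute $\hat f$ from $\cG_{n_2}$ and convert the first factor. This gives
\[
\Delta(\cD_{n_1}\otimes\cG_{n_2},\ \cG_{n_1}\otimes\cG_{n_2})\lesssim\rho_n.
\]
The last experiment is equivalent to $\cG_n$ by sufficiency.
\end{proof}

On the cube, both the threshold and the rate are sharp.

\begin{thm}[Exact order on the cube]\label{th:cube}
Fix $d\ge1$, $s>0$, $R>0$ and $\eps\in(0,1)$. Let $\|\cdot\|$ be the norm of the H\"older space $C^s$, the Sobolev space $H^s$, or a Besov space $B^s_{p,q}$ with $p\ge2$ and $q\ge1$, on $[0,1]^d$. Let $\Theta$ be the set of Lebesgue densities with $\eps\le f\le1/\eps$ and $\|f-1\|\le R$. There are constants $c,C>0$ such that the following hold for all large $n$.
\begin{enumerate}
\item If $s>d/2$, then both $\delta(\cD_n,\cG_n)$ and $\delta(\cG_n,\cD_n)$ lie between
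\[
c\,n^{-\frac{2s-d}{4s+2d}}\qquad\text{and}\qquad C\,n^{-\frac{2s-d}{4s+2d}} .
\]
\item If $s\le d/2$, then both deficiencies are at least $c$.
\end{enumerate}
In particular, $\cD_n$ and $\cG_n$ are asymptotically equivalent if and only if $s>d/2$.
\end{thm}

\begin{rem}[Comparison with dimension one]
For $d=1$ and H\"older balls with $s\le1$ we recover the rate of~\cite{RS}. For $s>1$ we know of no earlier upper bound of the right order, even when $d=1$. As $s\to\infty$, the exponent tends to the parametric value $1/2$ of~\cite{Ma}.
\end{rem}

\section{Applications}\label{sec:appl}

\subsection{Densities on the cube: the upper bound}
Let $k=\lfloor s\rfloor+1$. For $j\ge1$, let $\cV_j$ consist of the functions that are polynomials of degree less than $k$ on each dyadic cube of side $2^{-\lfloor j/d\rfloor}$. On such a cube $Q$ we have $\sup_Q|v|^2\lesssim|Q|^{-1}\int_Qv^2$, which gives Assumption~\ref{ass:V}. Each space in Theorem~\ref{th:cube} embeds in $B^s_{2,\infty}$. Whitney's inequality (see~\cite{DP}) gives
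\[
\dist_{L^2}(f,\cV_j)\lesssim2^{-s\lfloor j/d\rfloor}\|f\|_{B^s_{2,\infty}} .
\]
Thus Assumption~\ref{ass:s} holds with $\gamma=s/d$ when $s>d/2$. The upper bound in Theorem~\ref{th:cube} follows from Theorem~\ref{th:global}.

\subsection{Densities on the cube: the lower bound}\label{ssec:lower}
As in~\cite{BZ,RS}, we find a decision problem whose Bayes risks differ in the two experiments. If the loss takes values in $[0,1]$, then the Bayes risk in $\mathcal P$ exceeds the one in $\mathcal Q$ by at most $\delta(\mathcal P,\mathcal Q)$.

\emph{The prior.} Take a smooth $\Phi$, compactly supported in $(0,1)^d$, with $\int\Phi=0$, $\int\Phi^2=1$ and $\kappa:=\int\Phi^3\ne0$. Put $s'=\max(s,d/2)$ and
\[
\ell=\lfloor c_\circ n^{1/(2s'+d)}\rfloor,\qquad m=\ell^d,\qquad h=\sqrt{m/n}.
\]
Divide the cube into $m$ cubes of side $1/\ell$, and let $\Phi_i$ be the copy of $\Phi$, with the same height, on the $i$th cube. For $\sigma\in\{0,1\}^m$ set $f_\sigma=1+h\sum_i\sigma_i\Phi_i$. Each of our norms satisfies the interpolation inequality $\|v\|\lesssim\|v\|_\infty^{1-s/k}\|v\|_{C^k}^{s/k}$. Hence $\|f_\sigma-1\|\lesssim h\ell^s$, and all $f_\sigma$ lie in $\Theta$ if $c_\circ$ is small and $n$ is large. We have $m\to\infty$, $h\to0$ and
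\begin{equation}\label{eq:mh}
\sqrt m\,h\asymp n^{-\frac{2s'-d}{4s'+2d}}\le1 .
\end{equation}
Let the $\sigma_i$ be independent Bernoulli$(\pi)$ variables.

Consider one coordinate with squared error loss. Let $r_G$ be the Bayes risk of estimating $\sigma_i$ in $\cG_n$. Let $r(M)$ be the Bayes risk of estimating $\sigma_i$ from $M$ independent points with density $1+h\sigma_i\Phi$. The following is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:edge}
There are $\pi\in(0,1)$ and constants $c_0\in(0,1/4]$, $c_*\ne0$ and $c_{**}$ such that $r_G=c_0+O(h)$ and, for all $M\ge0$ and $y=Mh^2-1$,
\[
r(M)=r_G+c_*\kappa h+c_{**}y+O(h^2+y^2).
\]
The constants $\pi$ and $c_*$ do not depend on $\Phi$.
\end{lem}

\emph{The loss.} An action is a vector $a\in[0,1]^m$. Its loss is the probability that a sum of independent Bernoulli variables with parameters $(\sigma_i-a_i)^2$ exceeds $t:=\lfloor mr_G\rfloor$. This loss is a multilinear function of the parameters, and it is increasing in each of them. In both experiments the posterior is a product measure. Thus the posterior mean is an optimal action, and the posterior loss is the same multilinear function of the posterior variances.

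In $\cG_n$ the $m$ cubes are independent. So the Bayes risk is $F(r_G)$, where $F(p):=\pr(\Bin(m,p)>t)$.

In $\cD_n$ the numbers $M_i$ of points in the cubes are multinomial, and they are independent of $\sigma$ because $\int\Phi=0$. Given these numbers, the cubes are independent. So the Bayes risk is $\pr(\sum_iB_i>t)$, where the $B_i$ are conditionally independent Bernoulli$(r(M_i))$ variables.

\emph{The comparison.} The variables $y_i=M_ih^2-1$ satisfy $\sum_iy_i=0$ and $\E y_i^2\le h^2$. Put $\bar r=m^{-1}\sum_ir(M_i)$. Lemma~\ref{lem:edge} and the bound $0\le r\le1/4$ give
\begin{equation}\label{eq:rbar}
\E|\bar r-r_G-c_*\kappa h|\lesssim h^2,\qquad\E\,\frac1m\sum_i(r(M_i)-\bar r)^2\lesssim h^2 .
\end{equation}
In particular $\pr(\bar r<c_0/2)\lesssim h^2$. By Ehm's inequality~\cite{Ehm}, a sum of $m$ independent Bernoulli$(p_i)$ variables is within $\sum_i(p_i-\bar p)^2/(m\bar p(1-\bar p))$ of $\Bin(m,\bar p)$ in total variation, where $\bar p$ is the average of the $p_i$. The Bayes risk in $\cD_n$ is therefore $\E F(\bar r)+O(h^2)$.

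We have $F'(p)=m\,\pr(\Bin(m-1,p)=t)$. This is $O(\sqrt m)$ on $[c_0/2,1/2]$, and it is of exact order $\sqrt m$ when $p-r_G=O(m^{-1/2})$. By~\eqref{eq:rbar}, the Bayes risk in $\cD_n$ minus the one in $\cG_n$ equals
\[
F(r_G+c_*\kappa h)-F(r_G)+O(\sqrt m\,h^2).
\]
By~\eqref{eq:mh}, for large $n$ this has the sign of $c_*\kappa$ and is of order $\sqrt m\,h$. Replacing $\Phi$ by $-\Phi$ reverses the sign. Hence both deficiencies are $\gtrsim\sqrt m\,h$, and Theorem~\ref{th:cube} is proved. \qed

\subsection{Manifolds and mixed smoothness}

\begin{cor}\label{cor:ell}
Let $e_1=1,e_2,\dots$ be an orthonormal basis of $L^2(\mu)$ with $\sum_{k\le m}e_k(x)^2\le Km$ for all $m$ and $x$. Suppose that Assumption~\ref{ass:f} holds, and that $\sum_kk^{2\gamma}\la f,e_k\ra^2\le R^2$ on $\Theta$ for some $\gamma>1/2$. Then $\Delta(\cD_n,\cG_n)\lesssim\rho_n$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{th:global} with $\cV_j=\operatorname{span}(e_1,\dots,e_{2^j})$.
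\end{proof}

On a closed connected Riemannian manifold of dimension $d$, take the Laplace eigenfunctions. Their eigenvalues satisfy $1+\lambda_k\asymp k^{2/d}$, and $\sum_{\lambda_k\le\lambda}e_k(x)^2\lesssim1+\lambda^{d/2}$ by~\cite{Ho}. So the upper bound of Theorem~\ref{th:cube} holds for Sobolev balls of smoothness $s>d/2$ on the manifold.

On the $d$-dimensional torus, let the Fourier coefficients of $f$ be bounded in $\ell^2$ with the weights $\prod_i(1+|k_i|)^{s}$. Order the real trigonometric system by $\prod_i(1+|k_i|)$. There are $O(t\log^{d-1}t)$ frequencies for which this product is at most $t\ge2$, so the ellipsoid condition holds for every $\gamma<s$. For densities of mixed smoothness that satisfy Assumption~\ref{ass:f}, equivalence thus holds whenever $s>1/2$, in every dimension.

\section{Proofs of main results}\label{sec:proofs}

In this section we prove Proposition~\ref{prop:exp}. We keep the notation~\eqref{eq:S} and~\eqref{eq:theta}. For $z\in\R^N$, let $z_{(j)}$ be the vector that agrees with $z$ in block $j$ and is zero elsewhere. Put
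\[
z^{j,t}=z_{(1)}+\dots+z_{(j-1)}+t\,z_{(j)},\qquad 1\le j\le J,\quad 0\le t\le1 .
\]
These points trace a path from $0$ to $z$ that moves the coarse blocks first.

Let $X_1',\dots,X_n'$ be an independent copy of the sample, and let $z_i=n^{-1/2}(\varphi(X_i')-\varphi(X_i))$. Each pair $(S,S+z_i)$ is exchangeable, and
\begin{equation}\label{eq:lin}
\sum_i\E(z_i\mid X_1,\dots,X_n)=-S,\qquad\sum_i\E z_iz_i^T=2\Sigma .
\end{equation}
Let $z$ be a further copy of $z_1$, built from a new pair $(X,X')$. We write $\E_0$ for the expectation over $(X,X')$ alone. Put $\tau_j=(2^j/n)^{1/2}\le1$ and $K_1=4K/\eps^2$. By~\eqref{eq:ker}, $|z_{(j)}|^2\le K_1\tau_j^2$.

Let $D$ be the diagonal matrix that equals $4K_1\tau_j^2I$ on block $j$. For a standard Gaussian vector $G$, independent of everything else, and $r\in[0,1]$, define
\[
a=\sqrt{1-r^2},\qquad\Gamma_r=D+r^2\Sigma,\qquad W_r=aS+\Gamma_r^{1/2}G .
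\]
Thus $W_0$ and $W_1$ have the laws of $S$ and $Z$ with independent $N(0,D)$ noise added. Finally, set
\[
x^{j,t}=\Gamma_r^{-1/2}z^{j,t},\qquad x_i^{j,t}=\Gamma_r^{-1/2}z_i^{j,t},\qquad\cE_G(x)=\exp\bigl(\la x,G\ra-\tfrac12|x|^2\bigr).
\]

\subsection{The Stein identity}

\begin{lem}\label{lem:id}
For $0<r<1$ define
\begin{equation}\label{eq:V}
V_r=-\frac ra\sum_{j=1}^J\int_0^1\Bigl(\sum_{i=1}^nz_{i,(j)}\bigl(\cE_G(ax_i^{j,t})-1\bigr)-an\,\E_0\bigl[z_{(j)}\la x^{j,t},G\ra\bigr]\Bigr)dt .
\end{equation}
If $F$ is smooth, and $F$ and its first two derivatives grow at most exponentially, then
\[
\frac d{dr}\E F(W_r)=\E\la\nabla F(W_r),V_r\ra .
\]
Moreover, $\sup_r\E|V_r|^2<\infty$ for fixed $n$.
\end{lem}

\begin{proof}
Write $W=W_r$. Differentiating the two parts of $W$ gives
\begin{equation}\label{eq:ou}
\frac d{dr}\E F(W)=-\frac ra\E\la S,\nabla F(W)\ra+r\,\E\operatorname{tr}\bigl(\Sigma\nabla^2F(W)\bigr).
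\end{equation}
Exchangeability gives $\E F(W+az_i)=\E F(W)$. Using~\eqref{eq:lin} and then integrating along the path,
\begin{align*}
a\,\E\la S,\nabla F(W)\ra&=\sum_i\E\bigl[F(W+az_i)-F(W)-a\la z_i,\nabla F(W)\ra\bigr]\\
&=a\sum_{i,j}\int_0^1\E\bigl\la z_{i,(j)},\nabla F(W+az_i^{j,t})-\nabla F(W)\bigr\ra\,dt .
\end{align*}
Condition on both samples. Shifting $W$ by $az_i^{j,t}$ is the same as shifting $G$ by $ax_i^{j,t}$, and this shift has likelihood ratio $\cE_G(ax_i^{j,t})$. So $\nabla F(W+az_i^{j,t})$ may be replaced by $\nabla F(W)\cE_G(ax_i^{j,t})$. This produces the first term of~\eqref{eq:V}.

For a symmetric matrix $H$ we have $\sum_j\int_0^1\la z_{(j)},Hz^{j,t}\ra dt=\frac12\la z,Hz\ra$. By~\eqref{eq:lin},
\[
\operatorname{tr}(\Sigma H)=n\sum_j\int_0^1\E_0\la z_{(j)},Hz^{j,t}\ra\,dt .
\]
Take $H=\nabla^2F(W)$. For fixed $z$, Gaussian integration by parts gives
\[
\E\la z_{(j)},\nabla^2F(W)z^{j,t}\ra=\E\bigl[\la z_{(j)},\nabla F(W)\ra\la x^{j,t},G\ra\bigr].
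\]
So the second term of~\eqref{eq:ou} produces the second term of~\eqref{eq:V}.

Finally, the vectors $x^{j,t}$ are bounded because $\Gamma_r\succeq D$, and $\E(\cE_G(ax)-1)^2=e^{a^2|x|^2}-1$. The integrand in~\eqref{eq:V} therefore has $L^2$ norm at most a constant times $a$, with a constant that may depend on $n$.
\end{proof}

\subsection{From the identity to Markov kernels}
Let $\Lambda_r=\log\E e^{\la\theta,W_r\ra}$. Let $\pr_{\theta,r}$ be the measure on our probability space with density $e^{\la\theta,W_r\ra-\Lambda_r}$.

\begin{lem}\label{lem:flow}
The experiments $\Exp(W_0)$ and $\Exp(W_1)$ are close with error $\int_0^1\sd_{\theta,r}\la\theta,V_r\ra\,dr$.
\end{lem}

\begin{proof}
Put $v_r(w)=\E(V_r\mid W_r=w)$. Bayes' formula, with the Gaussian density of $W_r$ given the sample, provides a version that is Borel in $(r,w)$. By Lemma~\ref{lem:id}, the laws of $W_r$ and the field $v_r$ satisfy the hypotheses of Theorem~\ref{th:ags}. Let $\omega$ be the resulting path. Its law does not depend on $\theta$.

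On path space, consider the densities $L_r=\exp(\la\theta,\omega_r\ra-\Lambda_r)$. For fixed $r$, they form an experiment in which $\omega_r$ is sufficient, and it is therefore close to $\Exp(W_r)$ with error zero. It remains to bound $\E|L_1-L_0|$.

Lemma~\ref{lem:id} with $F=e^{\la\theta,\cdot\ra}$ shows that $\Lambda_r$ is absolutely continuous, with $\Lambda_r'=\E_{\theta,r}\la\theta,V_r\ra$. Along the path, $\dot L_r=L_r(\la\theta,v_r(\omega_r)\ra-\Lambda_r')$. Since $\omega_r$ has the law of $W_r$, and the density of $\pr_{\theta,r}$ is a function of $W_r$, Jensen's inequality gives
\[
\E|L_1-L_0|\le\int_0^1\E_{\theta,r}\bigl|\la\theta,v_r(W_r)\ra-\Lambda_r'\bigr|\,dr\le\int_0^1\E_{\theta,r}\bigl|\la\theta,V_r\ra-\Lambda_r'\bigr|\,dr .
\]
The last integrand is at most the standard deviation.
\end{proof}

\subsection{The variance under the tilted law}
We first measure the jumps against the noise. Since $\Gamma_r\succeq D+\eps r^2I$,
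\begin{equation}\label{eq:b}
|x^{j,t}|^2\le b_j(r)^2:=\sum_{k\le j}\frac{K_1\tau_k^2}{4K_1\tau_k^2+\eps r^2} .
\end{equation}
No block finer than $j$ appears here. This is what we gain from the order of the moves.

\begin{lem}\label{lem:b}
With $b=b_j(r)$, we have $\int_0^1e^{b^2/2}dr\lesssim1$ and $\int_0^1(rb+b^2)e^{b^2/2}dr\lesssim\tau_j$.
\end{lem}

\begin{proof}
For $r\ge\tau_j$, summing a geometric series gives $b^2\lesssim\tau_j^2/r^2\le1$. Both bounds follow on this range. For $r<\tau_j$, the terms of~\eqref{eq:b} with $\tau_k\le r$ sum to $O(1)$. There are at most $1+2\log_2(\tau_j/r)$ other terms, each at most $1/4$. So $b^2\le O(1)+\frac12\log_2(\tau_j/r)$. Since $1/(4\ln2)<1/2$, we get $(1+b^2)e^{b^2/2}\lesssim(\tau_j/r)^{1/2}$. The integral of the right side over $(0,\tau_j)$ is $2\tau_j$.
\end{proof}

\begin{lem}\label{lem:var}
If $B(u)\le1$, then for $0<r<1$, with $b_j=b_j(r)$,
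\[
\sd_{\theta,r}\la\theta,V_r\ra\lesssim\sqrt n\sum_{j=1}^Je^{b_j^2/2}\Bigl((rb_j+b_j^2)\|u_j\|_2+A(u)\|u_j\|_4\Bigr).
\]
\end{lem}

\begin{proof}
Under $\pr_{\theta,r}$, all the $X_i$, the $X_i'$ and $G$ remain independent. The $X_i'$ keep the density $f_0$. The $X_i$ have density $wf_0$, where $w=e^{ag}/\int f_0e^{ag}d\mu$. The vector $G^\circ=G-\Gamma_r^{1/2}\theta$ is standard Gaussian.

Fix $j$ and $t$. Abbreviate $x=x^{j,t}$, $b=b_j$, $A=A(u)$ and $w=w(X)$, and put
\[
\alpha=\la\theta,z_{(j)}\ra=g_j(X')-g_j(X),\qquad\beta=\la\theta,z^{j,t}\ra,\qquad\zeta=\alpha\,(we^{a\beta}-1).
\]
Here $\beta$ is the increment of $g_1+\dots+g_{j-1}+tg_j$ from $X$ to $X'$. Define $\alpha_i,\beta_i,x_i$ in the same way from $z_i$. Since $B(u)\le1$, the quantities $g$, $\beta$ and $w$ are $O(1)$, and $|we^{a\beta}-1|\lesssim|\beta|+|g(X)|+\|g\|_2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mom}
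\E_0\alpha^2\lesssim\|u_j\|_2^2,\qquad\E_0\alpha^2\beta^2+\E_0\zeta^2\lesssim A^2\|u_j\|_4^2 .
\end{equation}

We have $\cE_G(ax)=e^{a\beta}\cE_{G^\circ}(ax)$. So, up to a nonrandom constant, $\la\theta,V_r\ra$ equals $-\frac ra\sum_j\int_0^1U_{j,t}\,dt$, where
\[
U=U_{j,t}=\sum_{i=1}^n\alpha_i\bigl(e^{a\beta_i}\cE_{G^\circ}(ax_i)-1\bigr)-an\,\E_0\bigl[\alpha\la x,G^\circ\ra\bigr].
\]
We split the variance of $U$ under $\pr_{\theta,r}$ by conditioning on $G^\circ$.

\emph{The conditional variance.} Given $G^\circ$, the sum has independent and identically distributed terms. Hence, by~\eqref{eq:mom},
\begin{align}
\E\var(U\mid G^\circ)&\le n\,\E_0\Bigl[w\alpha^2\Bigl(e^{2a\beta}\bigl(e^{a^2|x|^2}-1\bigr)+(e^{a\beta}-1)^2\Bigr)\Bigr]\notag\\
&\lesssim a^2n\bigl(b^2e^{b^2}\|u_j\|_2^2+A^2\|u_j\|_4^2\bigr).\label{eq:v1}
\end{align}

\emph{The conditional mean.} Up to a constant, $\E(U\mid G^\circ)=U'+U''$, where
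\[
U'=n\,\E_0\bigl[\alpha\bigl(\cE_{G^\circ}(ax)-a\la x,G^\circ\ra\bigr)\bigr],\qquad U''=n\,\E_0\bigl[\zeta\,\cE_{G^\circ}(ax)\bigr].
\]
For fixed vectors $y,y'$ we have
\[
\cov\bigl(\cE_{G^\circ}(y),\cE_{G^\circ}(y')\bigr)=e^{\la y,y'\ra}-1,\qquad\cov\bigl(\cE_{G^\circ}(y),\la y',G^\circ\ra\bigr)=\la y,y'\ra.
\]
Expanding the exponential,
\begin{equation}\label{eq:chaos}
\var U'=\sum_{k\ge2}\frac{a^{2k}}{k!}\bigl|n\E_0[\alpha x^{\otimes k}]\bigr|^2,\qquad\var U''=\sum_{k\ge1}\frac{a^{2k}}{k!}\bigl|n\E_0[\zeta x^{\otimes k}]\bigr|^2 .
\end{equation}
Exchanging $X$ and $X'$ changes the signs of both $\alpha$ and $x$. So the term $k=2$ in $\var U'$ vanishes.

We claim that for every bounded function $\eta$ of $(X,X')$ and every $k\ge1$,
\begin{equation}\label{eq:tensor}
\bigl|n\E_0[\eta x^{\otimes k}]\bigr|^2\lesssim r^{-2}\,b^{2k-2}\,n\E_0\eta^2,
\end{equation}
with a constant that does not depend on $k$. The map $z\mapsto z^{j,t}$ is a linear contraction. So~\eqref{eq:lin} and the bounds on $\Sigma$ give
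\[
n\E_0xx^T\preceq2\eps^{-1}\Gamma_r^{-1}\preceq2\eps^{-2}r^{-2}I.
\]
View a $k$-tensor $T$ of norm one as a map from $\R^N$ to $(k-1)$-tensors, with Hilbert--Schmidt norm one. Then $|\la T,x^{\otimes k}\ra|\le b^{k-1}|Tx|$ and $n\E_0|Tx|^2\le2\eps^{-2}r^{-2}$. The Cauchy--Schwarz inequality and a supremum over $T$ prove~\eqref{eq:tensor}.

Inserting~\eqref{eq:tensor} and~\eqref{eq:mom} in~\eqref{eq:chaos}, we obtain
\begin{equation}\label{eq:v2}
\var U'+\var U''\lesssim a^2r^{-2}n\,e^{b^2}\bigl(b^4\|u_j\|_2^2+A^2\|u_j\|_4^2\bigr).
\end{equation}
Add~\eqref{eq:v1} and~\eqref{eq:v2}, take square roots, and multiply by $r/a$. Minkowski's inequality in $j$ and $t$ gives the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exp}}
Again only parameters with $B(u)\le1$ need attention. We first remove the added noise. Let $U$ be $S$ or $Z$, and let $\xi_D\sim N(0,D)$ be independent of $U$. Tilt the pair $(U,\xi_D)$ by $e^{\la\theta,U+\xi_D\ra}$. The sum is sufficient, so this experiment is close to $\Exp(U+\xi_D)$ with error zero. It is also the product of $\Exp(U)$ and $N(D\theta,D)$. Replacing the second factor by $N(0,D)$ costs at most
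\[
\la\theta,D\theta\ra^{1/2}=\Bigl(4K_1\sum_{j\le J}2^j\|u_j\|_2^2\Bigr)^{1/2}\lesssim B(u).
\]
Thus $\Exp(S)$ is close to $\Exp(W_0)$, and $\Exp(Z)$ is close to $\Exp(W_1)$, both with error $O(B(u))$. By Lemmas~\ref{lem:flow}, \ref{lem:b} and~\ref{lem:var}, the experiments $\Exp(W_0)$ and $\Exp(W_1)$ are close with error at most a constant times
\[
\sqrt n\sum_{j\le J}\bigl(\tau_j\|u_j\|_2+A(u)\|u_j\|_4\bigr)\le B(u)+\sqrt nA(u)^2 .
\]
None of the kernels used depends on $f$. \qed

\section{Preliminary estimators}\label{sec:est}

We now prove Lemma~\ref{lem:est}. It asks for an $L^4$ rate, while Assumption~\ref{ass:s} gives approximation only in $L^2$. We bridge the gap by minimum distance estimation in a weak norm, in the spirit of Nemirovski~\cite{Ne}. Moment bounds in this section hold for every $q\ge1$, uniformly in $f\in\Theta$, with constants that may depend on $q$.

Choose $p>4$ large and $\eta\in(0,1/2)$ small, so that $\lambda:=(p-4)/(2p-4)$ satisfies
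\begin{equation}\label{eq:p}
\lambda\gamma>(1-\lambda)(\tfrac12+\eta).
\end{equation}
This is possible because $\gamma>1/2$ and $\lambda\to1/2$ as $p\to\infty$. H\"older's inequality gives $\|v\|_4\le\|v\|_2^\lambda\|v\|_p^{1-\lambda}$.

\begin{lem}\label{lem:md}
Let $\nu\ge1$. Suppose that for $2\le2^j\le\nu$ we have statistics $\tilde f_j\in H_j$ with
\begin{equation}\label{eq:level}
\bigl\|\,\|\tilde f_j-f_j\|_p\bigr\|_{L^q(\pr)}\lesssim(2^j/\nu)^{1/2}.
\end{equation}
Then there is an estimator $\hat f\in\Theta_0$ with
\[
\|A(f-\hat f)\|_{L^q(\pr)}\lesssim\nu^{-\gamma/(1+2\gamma)},\qquad\|B(f-\hat f)\|_{L^q(\pr)}\lesssim\rho_\nu .
\]
\end{lem}

\begin{proof}
Put $m=\nu^{1/(1+2\gamma)}$, $\varrho=m^{-\gamma}$ and $y_j=2^j/m$. Then $(2^j/\nu)^{1/2}=\varrho y_j^{1/2}$ and $\varrho\sqrt m=\rho_\nu$. For $f'\in\Theta$ define
\[
T(f')=\sum_{2\le2^j\le\nu}\frac{\|\tilde f_j-f_j'\|_p}{\varrho\,y_j^{1/2}\max(y_j,1/y_j)^\eta}.
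\]
By~\eqref{eq:level}, $\|T(f)\|_{L^q(\pr)}\lesssim1$. Let $\hat f$ be the first element of $\Theta_0$, in a fixed enumeration, with $T(\hat f)\le\inf_{\Theta_0}T+1$. The function $T$ is continuous for the $L^2$ norm, so $T(\hat f)\le T(f)+1$. Put $u=f-\hat f$ and $T_*=2T(f)+1$. The triangle inequality and Assumption~\ref{ass:s} give
\[
\|u_j\|_p\le T_*\varrho\,y_j^{1/2}\max(y_j,1/y_j)^\eta\quad(2^j\le\nu),\qquad\|u_j\|_2\lesssim\varrho\,y_j^{-\gamma}\quad(j\ge1).
\]
By the first bound, the levels with $y_j\le1$ contribute $O(T_*\varrho)$ to $A(u)$ and $O(T_*\varrho\sqrt m)$ to $B(u)$. By the second, the levels with $y_j>1$ contribute $O(\varrho\sqrt m)$ to $B(u)$, since $\gamma>1/2$.

It remains to bound the contribution of these levels to $A(u)$. For $m<2^j\le\nu$, interpolation gives
\[
\|u_j\|_4\lesssim T_*\varrho\,y_j^{-\lambda\gamma+(1-\lambda)(1/2+\eta)},
\]
which sums to $O(T_*\varrho)$ by~\eqref{eq:p}. For $2^j>\nu$, Assumption~\ref{ass:V} gives $\|u_j\|_4\lesssim2^{j/4}\|u_j\|_2\lesssim2^{j(1/4-\gamma)}$. These terms sum to $O(\nu^{1/4-\gamma})$. This is $O(\varrho)$, because $\gamma-\frac14\ge\gamma/(1+2\gamma)$ for $\gamma\ge1/2$.
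\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:est}]
Since $\sqrt n\,n^{-2\gamma/(1+2\gamma)}=\rho_n$, it suffices to verify~\eqref{eq:level} with $\nu=n$. By Minkowski's inequality, it is enough to bound the moments of $\tilde f_j(x)-f_j(x)$ uniformly in $x$. Let $k_j(x,y)=\la\psi_j(x),\psi_j(y)\ra$. By~\eqref{eq:ker}, both $|k_j(x,y)|$ and $\|k_j(x,\cdot)\|_2^2$ are at most $K2^j$.

\emph{The density experiment.} Take $\tilde f_j(x)=n^{-1}\sum_ik_j(x,X_i)$, which has mean $f_j(x)$. By Bernstein's inequality, its centered $L^q(\pr)$ norm is $O((2^j/n)^{1/2}+2^j/n)$. This proves~\eqref{eq:level} for $2^j\le n$.

\emph{The white noise experiment.} Here we observe $\sqrt f$, on which we have made no approximation assumption. We start from a crude estimator and improve it a bounded number of times. By sufficiency, $\cG_n$ splits into any fixed number of independent white noise experiments with sizes proportional to $n$. Each step uses a new one, and we denote its size by $n$ again.

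For the first step choose $j$ with $2^j\asymp\sqrt n$. Let $\mathcal N$ be a maximal $3R2^{-\gamma j}$-separated subset of $\Theta$ in $L^2$. Its projections on $\cV_j$ are bounded and $R2^{-\gamma j}$-separated, so $\log|\mathcal N|\lesssim\sqrt n\log n$ by a volume comparison. Let $\check f$ maximize $Y(\sqrt{f'})$ over $f'\in\mathcal N$, and let $f^\circ$ be a point of $\mathcal N$ nearest to $f$. Every $\sqrt{f'}$ has norm one. So the inequality $Y(\sqrt{\check f})\ge Y(\sqrt{f^\circ})$ gives
\[
\bigl\|\sqrt f-\sqrt{\check f}\bigr\|_2^2\le\bigl\|\sqrt f-\sqrt{f^\circ}\bigr\|_2^2+2n^{-1/2}\max_{f'\in\mathcal N}|\xi(\sqrt{f'})| .
\]
The right side has $L^q(\pr)$ norm $O(n^{-1/5})$, and the left side is $\gtrsim\|f-\check f\|_4^4$ by Assumption~\ref{ass:f}. Hence, with $\beta=1/20$,
\begin{equation}\label{eq:crude}
\bigl\|\,\|f-\check f\|_4\bigr\|_{L^q(\pr)}\lesssim n^{-\beta}.
\end{equation}

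Suppose now that an estimator $\check f$, with countably many values in $\Theta$, satisfies~\eqref{eq:crude} for some $\beta>0$. From an independent observation $Y$ form
\[
\tilde f_j(x)=n^{-1/2}\,Y\bigl(\sqrt{\check f}\,k_j(x,\cdot)\bigr)-\check f_j(x).
\]
Given $\check f$, this is Gaussian with variance $O(2^j/n)$. Since $2\sqrt{f\check f}-\check f=f-(\sqrt f-\sqrt{\check f})^2$, its mean differs from $f_j(x)$ by at most
\[
\|k_j(x,\cdot)\|_2\,\bigl\|\sqrt f-\sqrt{\check f}\bigr\|_4^2\lesssim2^{j/2}\|f-\check f\|_4^2 .
\]
So~\eqref{eq:level} holds with $\nu=n^{\min(1,4\beta)}$. As $\|u\|_4\le A(u)$, Lemma~\ref{lem:md} gives a new estimator that satisfies~\eqref{eq:crude} with exponent $\min(1,4\beta)\,\gamma/(1+2\gamma)$. While $4\beta<1$, each step multiplies $\beta$ by $4\gamma/(1+2\gamma)>1$. After a number of steps that depends only on $\gamma$, we have $4\beta\ge1$. One more step gives~\eqref{eq:level} with $\nu=n$.
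\end{proof}

\section{Closing remarks and further work}\label{sec:closing}

\subsection{Critical smoothness}
Theorem~\ref{th:cube} settles the problem for balls. In dimension one, \cite{BCLZ} also proves equivalence for certain compact classes of smoothness exactly $1/2$, and our result does not include those. Our local bound adds the contributions of the levels in $\ell^1$, and the iteration in Section~\ref{sec:est} needs $\gamma>1/2$.

\begin{question}
Does equivalence hold for every compact subset of $H^{d/2}$ that consists of densities bounded above and below?
\end{question}

\subsection{Small densities}
We did not track the dependence on $\eps$. For $d=1$ and $s\le1$, the effect of small densities is described in~\cite{RS}.

\begin{question}
What is the order of $\Delta(\cD_n,\cG_n)$ in dimension $d$ when the lower bound on the densities tends to zero?
\end{question}

\subsection{Dependent observations}
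The identity in Lemma~\ref{lem:id} comes from exchangeability and the linearity condition in~\eqref{eq:lin}. The main use of independence is in the conditional variance bound~\eqref{eq:v1}. Pairs with an approximate linearity condition exist in many dependent models.

\begin{question}
Can the argument give a Gaussian approximation, in Le Cam's sense, for the estimation of a smooth transition density of a Markov chain?
\end{question}

\appendix

\section{Computations for Lemma~\ref{lem:edge}}\label{app}

Let $\Lambda$ be the log likelihood ratio of $\sigma_i=1$ against $\sigma_i=0$. The Bayes risk is the expected posterior variance. It equals $\E\chi(\Lambda)$, computed under $\sigma_i=0$, where
\[
\chi(\lambda)=\frac{\pi(1-\pi)e^\lambda}{1-\pi+\pi e^\lambda}.
\]
The function $\chi$ and all its derivatives are bounded. Put $c_k=\E\chi^{(k)}(\Lambda_0)$ with $\Lambda_0\sim N(-1/2,1)$. Then $c_0\in(0,1/4]$, since it is itself an expected posterior variance.

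In the white noise experiment $\Lambda\sim N(-v/2,v)$, where
\[
v=4h^{-2}\int\bigl(\sqrt{1+h\Phi}-1\bigr)^2=1-\tfrac12\kappa h+O(h^2).
\]
Therefore
\begin{equation}\label{eq:rG}
r_G=c_0+\tfrac14\kappa h\,(c_1-c_2)+O(h^2).
\end{equation}

In the density experiment, $\Lambda$ is a sum of $M=h^{-2}(1+y)$ independent copies of $\log(1+h\Phi(U))$, with $U$ uniform. The lemma is trivial for $|y|>1/2$, so let $|y|\le1/2$. Each summand is $O(h)$. Up to errors $O(h^4)$, its first three cumulants are
\[
-\tfrac12h^2+\tfrac13\kappa h^3,\qquad h^2-\kappa h^3,\qquad\kappa h^3 .
\]
Replace the summands one at a time by normal variables with the same mean and variance, and call the final sum $\Lambda^*$. By Taylor's formula, each replacement changes $\E\chi$ by $\frac16\kappa h^3\E\chi'''(T)+O(h^4)$, where $T$ is the sum of the other terms. The same replacement argument, applied to $\chi'''$, gives $\E\chi'''(T)=\E\chi'''(\Lambda^*)+O(h)$. Hence
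\[
r(M)=\E\chi(\Lambda^*)+\tfrac16M\kappa h^3\,\E\chi'''(\Lambda^*)+O(h^2).
\]
Expanding in the mean and the variance of $\Lambda^*$,
\[
r(M)=c_0+c_1\bigl(\tfrac13\kappa h-\tfrac12y\bigr)+\tfrac12c_2\,(y-\kappa h)+\tfrac16c_3\kappa h+O(h^2+y^2).
\]
Subtracting~\eqref{eq:rG} gives the lemma with $c_{**}=(c_2-c_1)/2$ and $c_*=(c_1-3c_2+2c_3)/12$.

It remains to choose $\pi$ with $c_*\ne0$. Put $\iota=\pi/(1-\pi)$. For $k\le3$ and all $\lambda$,
\[
\frac{\chi^{(k)}(\lambda)}{1-\pi}=\iota e^\lambda-2^k\iota^2e^{2\lambda}+O(\iota^3e^{3\lambda}).
\]
In $c_1-3c_2+2c_3$ the terms linear in $\iota$ cancel. Since $\E e^{2\Lambda_0}=e$, what remains is $(1-\pi)(-6e\,\iota^2+O(\iota^3))$. This is nonzero for small $\pi$. \qed

\end{document}
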